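\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\kk}{\mathbf{k}}

\title{Tilings of the $3$-Sphere by Small Congruent Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the unit $3$-sphere can be tiled by finitely many congruent polyhedra of arbitrarily small diameter, each with connected interior. This answers the $3$-dimensional version of Problem 60 of the Scottish Book in its polyhedral form. The tile is obtained from a nearly perfect hypergraph matching by absorption. The absorption needs only finitely many cuts because left and right multiplications of quaternions commute.
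\end{abstract}

\section{Introduction}

We study how small the tiles can be in a tiling of a sphere by congruent polyhedra. On $S^2$, the edge-to-edge tilings by congruent polygons have been classified. Triangles were treated by Sommerville \cite{so} and by Ueno and Agaoka \cite{ua}, quadrilaterals by Cheung, Luk and Yan \cite{cly} and by Cheung and Luk \cite{cl}, and pentagons in a series ending with \cite{cly2}. In these lists, the number of tiles is unbounded only for the earth map tilings and their modifications, whose tiles become thin but never short.

It is natural to ask whether this reflects a general law. In Problem 60 of the Scottish Book \cite{sb}, Ruziewicz asked whether the sphere can be divided into congruent closed connected regions of arbitrarily small diameter, with boundaries that are (a) polygons, (b) curves of finite length, or (c) sets of measure zero. The question makes sense in every dimension. It belongs with Hilbert's eighteenth problem on tilings by congruent polyhedra, for which see \cite{gs}.

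Two general results point to a negative answer. The quotient of a unit sphere of dimension at least $2$ by a finite group has diameter bounded below by a universal constant, by Gorodski, Lange, Lytchak and Mendes \cite{gllm}. So a group cannot act transitively on small tiles. At the other extreme, Conley, Greb\'ik and Pikhurko \cite{cgp} proved that no measurable set tiles a sphere by a generic list of rotations. We show that in dimension $3$ the answer is nevertheless positive. A {\em polyhedron} is a finite union of $3$-dimensional convex spherical polytopes.

\begin{theorem*}
For every $\varepsilon>0$, there are a polyhedron $A\subset S^3$, with connected interior and diameter less than $\varepsilon$, and isometries $g_1,\dots,g_f$ of $S^3$, such that $g_1A,\dots,g_fA$ cover $S^3$ and have pairwise disjoint interiors.
\end{theorem*}

So the $3$-dimensional analogues of (a), (b) and (c) all have positive answers. The tile is not convex, we do not claim that it is a topological ball, and mirror images are used. The proof relies on the local product structure of $SO(4)$. It does not settle the question for polygons on $S^2$.

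Our tiling is invariant under a cyclic group $H$ of very large order. Modulo $H$ there are only $q$ tiles, and choosing the tile amounts to choosing a perfect matching in an infinite $q$-uniform hypergraph of large degree. We follow the scheme developed for the existence of designs by Keevash \cite{ke} and by Glock, K\"uhn, Lo and Osthus \cite{gklo}, and refined by Delcourt and Postle (see \cite{po}): reserve, absorbers, regularity boost, nibble and cover down. That scheme is not new. The work lies in choosing the positions of the tiles so that absorbers exist, in removing the scissors congruence obstructions, and in making the tile connected. Rerouting paths through a commuting group is familiar from Gaboriau's work on the cost of direct products \cite{ga}. Joining the parts of a tile by bridges has a precedent for translational tilings in the work of Greenfeld and Kolountzakis \cite{gk}.

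The paper is organised as follows. Section \ref{SecBasic} gives the tools and the strategy. Section \ref{SecPos} fixes the positions of the tiles, and Section \ref{SecAbs} constructs the absorbers. Section \ref{SecNear} covers everything outside a reserved set. Section \ref{SecGeom} connects the tile and completes the tiling.

\section{Basic Tools}\label{SecBasic}

\subsection{Concepts and Notations}

\subsubsection*{Sphere}

We regard $S^3$ as the unit quaternions and $S^2$ as the pure unit quaternions. Let $n$ be a large integer, divisible by $16$ and by finitely many further constants that will appear. Let $H$ be the group of left multiplications by the powers of $e^{2\pi\ii/n}$. It acts freely, and we put $X=H\backslash S^3$. Sets of diameter less than $2\pi/n$ embed in $X$.

The Hopf map $\Phi(x)=\bar x\,\ii\,x$ is $2$-Lipschitz and is defined on $X$. We call $\Phi(x)\in S^2$ the {\em shadow} of $x$. A right multiplication rotates all shadows, and every rotation of $S^2$ arises in this way. For an isometry $p$, the fibres of $\Phi p$ are great circles, called {\em $p$-fibres}. Every great circle has the form $e^{tu}x$ with $u\in S^2$. It follows that a great circle makes a constant angle with the $p$-fibres, and that $\Phi p$ maps it at constant speed twice around a circle whose radius is the sine of this angle.

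\subsubsection*{Group}

A {\em letter} is $e^{\alpha\ii}$ or $e^{\alpha\jj}$ with $\alpha\in\frac{2\pi}{n}\mathbb Z$. Let $\Gamma$ be the group generated by the letters. Conjugation by $e^{\pi\ii/4}$ shows that it also contains $e^{\alpha\kk}$. Let $G$ be the group of isometries
\[
x\mapsto\lambda x\rho,\qquad x\mapsto\lambda\bar x\rho,\qquad \lambda,\rho\in\Gamma.
\]
An element of $\Gamma$ or $G$ is {\em short} if it is given by a word whose number of letters is bounded independently of $n$. All constants, including those in $O(\cdot)$, are independent of $n$.

\subsubsection*{Tiling equation}

We shall choose a set $P$ of $q$ short elements of $G$. The tiles will be $hpA$, with $h\in H$ and $p\in P$. The {\em images} of $a\in S^3$ are the $q$ points $Hpa\in X$. We say that $a$ {\em lies over} each of them. For given $x$ and $p$, the solutions of $Hpa=x$ are $n$ equally spaced points of a $p$-fibre. For a function $F$ on $S^3$, put
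\[
TF(x)=\sum_{p\in P}\ \sum_{Hpa=x}F(a).
\]
If $\delta_a$ is the indicator function of $a$, then $T\delta_a=\sum_p\delta_{Hpa}$. A polyhedron $A$ is a {\em packing} if $T1_A\le1$, and it gives a tiling if
\begin{equation}\label{TileEq}
T1_A=1.
\end{equation}
Relations between polyhedra and their indicator functions are understood up to null sets. A {\em polyhedral function} is an integer combination of indicator functions of polyhedra.

\subsection{Technique}

\subsubsection*{Combinatorics}

Besides Chernoff's bound, we use three known results.

\begin{itemize}
\item (McDiarmid \cite{mc}) If changing the $i$-th of several independent variables changes $\xi$ by at most $c_i$, then $\mathbb P(|\xi-\mathbb E\xi|\ge t)\le2\exp(-2t^2/\sum c_i^2)$.

\item (Haxell \cite{ha}) If the vertices of a finite graph of maximum degree $\Delta$ are divided into non-empty classes of size at least $2\Delta$, then some independent set meets every class.

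\item (Ehard, Glock and Joos \cite[Theorem 1.2]{egj}) Let $q\ge2$ and $\kappa=1/(100q^2)$, and let $\Delta$ be large. Suppose a $q$-uniform hypergraph with edge set $E$ has degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\kappa^2})$ edges. Suppose at most $\exp(\Delta^{\kappa^2})$ functions $\omega\colon E\to[0,\infty)$ are given, each with $\omega(E)\ge\Delta^{3/2}\max\omega$. Then there is a matching $\mathcal M$ with $\omega(\mathcal M)=(1\pm\Delta^{-\kappa})\,\omega(E)/\Delta$ for all of them.
\end{itemize}

\subsubsection*{Geometry}

\begin{lem}\label{ShortLem}
Every unit quaternion is within $O(n^{-3/2})$ of a product of an absolutely bounded number of letters.
\end{lem}

\begin{proof}
Euler angles give accuracy $O(1/n)$. For $\alpha,\alpha'=O(n^{-1/2})$, the commutator of $e^{\alpha\ii}$ and $e^{\alpha'\jj}$ is $\exp(2\alpha\alpha'\kk+O(n^{-3/2}))$. Fix $\alpha$ of order $n^{-1/2}$ and vary $\alpha'$. This corrects the $\kk$-component of the error. The other two components are corrected in the same way.
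\end{proof}

The next lemma is where the dimension matters. It rewrites a word that wanders over the sphere as a word that hardly moves a given point.

\begin{lem}[Zigzag Lemma]\label{ZigLem}
Let $o,\lambda,\rho\in S^3$, and let $N$ be odd. For $0\le i\le N$, let $c_i(0),\dots,c_i(M)$ be a sequence in $S^3$, such that
\[
c_0(0)=1,\quad c_i(0)=1\ \ (i\text{ odd}),\quad c_i(M)=\lambda\ \ (i\text{ even}),\quad c_N(M)=o\bar\rho\bar o.
\]
Suppose $c_i(t)$ is within $\delta$ of $c_i(t+1)$ and of $c_{i+1}(t)$. Then one can pass from the identity to $x\mapsto\lambda x\rho$ through isometries $x\mapsto LxR$ that move $o$ by at most $2\delta$. Each move takes $L$ one step along an even sequence, or $o\bar R\bar o$ one step along an odd sequence.
\end{lem}

\begin{proof}
Let the pair $(L,o\bar R\bar o)$ run forwards along $(c_0,c_1)$, backwards along $(c_2,c_1)$, forwards along $(c_2,c_3)$, and so on, ending forwards along $(c_{N-1},c_N)$. In each run, move the two coordinates alternately, beginning with $L$. The distance from $LoR$ to $o$ equals the distance from $L$ to $o\bar R\bar o$, which is at most $2\delta$.
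\end{proof}

In applications, $\lambda o\rho$ is close to $o$, and $c_0,c_N$ come from the partial products of words for $\lambda,\rho$, cut into small steps. These are curves from $1$ to nearly the same point. Since $S^3$ is simply connected, we obtain the other sequences by following the curves of a homotopy, from $1$ forwards for odd $i$, and from $\lambda$ backwards for even $i$.

We say that two sets {\em touch} if their boundaries share a $2$-dimensional piece.

\begin{lem}\label{WadaLem}
Suppose each tetrahedron of a finite simplicial complex in $S^3$ has a non-empty finite list. Then each tetrahedron can be cut into polyhedra with connected interiors, one for each entry of its list, with the following property. Each part touches every face of its tetrahedron, every other part of it, and every part of every tetrahedron sharing a face with it.
\end{lem}

\begin{proof}
Choose distinct points for all the required contacts. In each tetrahedron, give each entry but one a thin neighbourhood of a polygonal tree joining its contact points. In dimension $3$, the trees can be taken disjoint apart from these points. The remainder has connected interior, and we give it to the last entry.
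\end{proof}

We use the lemma as follows. Suppose a union of tetrahedra has connected interior, and each of their lists has an entry with a certain property. Then the parts with this property also form a set with connected interior, which touches every face of these tetrahedra.

\subsection{Strategy}

The tile lies near $1\in S^3$. We choose $P$ so that replacing a point $a$ of the tile by $ra$, for suitable $r$ fixing $1$, changes only some of its images. Such replacements push an error at any point of $X$ into a small region. There Zigzag Lemma lets us cancel errors that are related by $G$. This gives absorbers, which can cover or leave uncovered $q$ prescribed $G$-congruent sets.

We place a network of absorbers, and cover all of $X$ outside a reserved set. Then we thread a thin tube through all parts of the tile and repair the damage. What remains uncovered is divisible by $q$ up to scissors congruence, and the network absorbs it.

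The constants are chosen in the order
\[
b;\quad \gamma_t,\,K;\quad \gamma'_e,\,q;\quad U;\quad d_1;\quad d_0;\quad M_1,\,M_2;\quad w;\quad \eta;\quad n.
\]

\section{Positions of the Tiles}\label{SecPos}

Fix a small $b<\varepsilon/300$. Let $B$ and $B'$ be the balls about $1$ of radii $100b$ and $50b$. Let $K_\infty$ be the abelian group of the maps $x\mapsto gx\bar g$ and $x\mapsto g\bar x\bar g$, with $g\in e^{\mathbb R\kk}$. On the tangent space at $1$, these are the rotations about $\kk$ and their negatives. Put $u=\frac12(\sqrt3\,\ii+\kk)$.

Let $\psi$ be a function on $S^2$. An isometry $\gamma$ {\em serves} $y\in S^2$ for $\psi$ if some $a$ within $b$ of $1$ satisfies
\[
\Phi\gamma a=y,\qquad \psi(\Phi\gamma ra)<\psi(y)\quad\text{for all }r\in K_\infty\setminus\{1\}.
\]

\begin{lem}\label{PeakLem}
Suppose $\psi$ is smooth near $y$, with non-zero gradient. Then there is $\gamma\in SO(4)$, whose fibre through $1$ has direction $u$, such that all isometries near $\gamma$ serve all points near $y$, with $a$ varying continuously.
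\end{lem}

\begin{proof}
Let $\ell=(-\ii+\jj+\sqrt3\,\kk)/\sqrt5$, which is orthogonal to $u$. For $v$ near $\ell$, the function $r\mapsto\langle\ell,rv\rangle$ on $K_\infty$ has a unique maximum, which is non-degenerate. The maximum is at $r=1$ exactly when $v$ lies in the plane spanned by $\ell,\kk$. This plane is transverse to $u$.

For small $s$, choose $\gamma$ taking $e^{s\ell}$ to a point with shadow $y$, such that its derivative at $1$ takes $u$ to the direction of the Hopf fibre, and $\ell$ to within $O(s)$ of the direction of the gradient of $\psi\Phi$. As $s\to0$, the maps $v\mapsto\Phi\gamma e^{sv}$ and $v\mapsto\psi(\Phi\gamma e^{sv})$, recentred and rescaled, converge smoothly to the projection along $u$ and to $\langle\ell,v\rangle$. So for small $s$, the points $a$ with a strict maximum at $r=1$ form a surface transverse to the $\gamma$-fibres. Its shadow contains an open set, and we move this set over $y$ by a right multiplication of size $o(s)$. These properties persist under small changes of $\gamma$.
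\end{proof}

Let $\theta$ be the distance from $\ii$ in $S^2$. We divide $S^2$ into the {\em north cap} $\theta\le2b$, the {\em south cap} $\theta\ge\frac34\pi$, and the {\em belt} between them. By Lemma \ref{PeakLem} and compactness, there are $\gamma_1,\dots,\gamma_J$ such that each point of the caps is served for $\psi=\langle\cdot,\jj\rangle$, and each point of the closed belt is served for $\psi=\theta$. We list each isometry twice, and we remain free to perturb them.

Let $r_t\in K_\infty$ be a rotation whose order is the $t$-th odd prime. Let
\[
\sigma(x)=e^{\pi\kk/8}\,\bar x\,e^{-\pi\kk/8}.
\]
Let $K$ be the finite group generated by $\sigma,r_1,\dots,r_J$, and let $K_t$ be the subgroup generated by all of these except $r_t$. For suitably divisible $n$, the elements of $K$ are short. We take
\begin{equation}\label{DefP}
P=\{1\}\cup\bigcup_{t}\gamma_tK_t\cup\bigcup_{e}\gamma'_eK,
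\end{equation}
where the $\gamma'_e\in SO(4)$ also have fibres of direction $u$ at $1$. Their purpose is to spread the tiles evenly.

Fix a smooth radial function $F_0\ge0$, supported in $B$ and equal to $1$ on $B'$. The mean of $F_0\circ p^{-1}$ on the Hopf fibre over $y$ is a smooth function $\chi(y,y')$ of $y$ and $y'=\Phi p1$.

\begin{lem}\label{QuadLem}
For every $\varepsilon'>0$, we can choose the $\gamma'_e$, and perturb the $\gamma_t$ arbitrarily little, so that $|\sum_{p\in P}\chi(y,\Phi p1)-\mu|<\varepsilon'$ for all $y$, where $\mu>0$ is a constant.
\end{lem}

\begin{proof}
The sum is a quadrature for the integral of $\chi(y,\cdot)$, which does not depend on $y$. There are $J+1$ special nodes, of weights $1$ and $|K_t|$, and the other nodes have weight $|K|$. Use height and longitude about $\kk$, in which area is uniform. Take $m^2$ parallels with $m$ nodes on each. Divide the interval of heights in proportion to the total weights of the parallels, and divide each parallel in proportion to the weights of its nodes. Put the parallels and the nodes at the midpoints. The special nodes can be placed within $O(1/m)$ of any prescribed points.

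Replacing the sum on a parallel by the corresponding integral costs $O(m^{-3})$ if the nodes are equally spaced, and $O(1/m)$ on each of the $O(1)$ other parallels. The mean over a parallel is a smooth function of the height. So the midpoint rule in the height costs $O(m^3\cdot m^{-4})$. The total error is $O(1/m)$. After a small rotation, the node of weight $1$ is $\ii=\Phi(1)$. Right multiplications realise all the other nodes.
\end{proof}

We take $\varepsilon'=1/(10C_0)$, where $C_0$ is a constant from the proof of Proposition \ref{FracProp} that does not depend on the $\gamma'_e$. This fixes $q$, and we assume $2q\mid n$.

Let $P^+$ consist of $1,\sigma,\sigma^2,\sigma^3,r_1,\dots,r_J$ and the full cosets $\gamma_tK$ and $\gamma'_eK$. For $p\in P^+$, a $p$-fibre is {\em exceptional} if $\Phi p'$ is constant on it for some $p'\in P^+\setminus\{p\}$, or if $\Phi p'=\Phi p''$ on it for some distinct $p',p''\in P^+$. Let $\Sigma\subset S^2$ be the set of the values of the maps $\Phi p$ on their exceptional fibres. Let $\Sigma_t$ be the part that comes from $p\in\gamma_tK$.

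\begin{lem}\label{GenLem}
After an arbitrarily small perturbation of the $\gamma_t$ and $\gamma'_e$, there are finitely many exceptional fibres, the sets $\Sigma_t$ are pairwise disjoint, and no $p^{-1}e^{\alpha\ii}p'$, with $p,p'\in P$ and $\alpha\in\mathbb R$, is a reflection in a great $2$-sphere.
\end{lem}

\begin{proof}
Since $u$ is neither parallel nor orthogonal to $\kk$, a perturbation of the left factors makes the fibrations of all $p\in P^+$ distinct. Two distinct Hopf fibrations share at most two fibres.

Consider $p',p''$ in the same coset $\gamma K$, and let $u'$ be the direction of the $\gamma$-fibre at $1$. After a change of variable by an element of $K$, the equation $\Phi p'a=\Phi p''a$ becomes $(ra)\bar a\in e^{\mathbb Ru'}$, with $r\ne1$.

If $ra=ga\bar g$, this says that $a\bar g\bar a$ lies on the great circle $\bar ge^{\mathbb Ru'}$. That circle lies in the conjugacy class of $\bar g$ only if $r$ is a half turn and $u'\perp\kk$, which does not occur in $P^+$. So the solutions form at most two circles.

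If $ra=g\bar a\bar g$, the equation says $(\bar g\bar a)^2\in\bar g^2e^{\mathbb Ru'}$. By the choice of $\sigma$, we have $g^2\ne\pm1$. So this circle misses $-1$, and the solutions form an algebraic curve. In particular, no reflection occurs. In both cases, only finitely many fibres consist of solutions.

Now perturb the right factors. This keeps all the fibrations, and rotates the shadows for each coset independently. For $p',p''$ in different cosets, at most one relative rotation gives $\Phi p'=\Phi p''$ on a given fibre. The exceptions are the finitely many fibres on which both maps are constant, each of which allows a circle of rotations. Since the fibres form $2$-dimensional families, generic rotations give no such equality. Generic right factors also separate the sets $\Sigma_t$. They exclude the remaining reflections too, because $x\mapsto\lambda\bar x\rho$ is a reflection only when $\rho=-\lambda$.
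\end{proof}

We fix $\Sigma$ and the exceptional fibres. Then we replace each $\gamma_t$ and $\gamma'_e$ by a short element within $O(n^{-3/2})$, using Lemma \ref{ShortLem}. This does not affect any of the estimates below.

Each point of $S^2$ is served twice, and the $\Sigma_t$ are disjoint. So by compactness, there is $\beta_0>0$ such that every $x\in X$ has a {\em window}. This is an index $t$, with $\Phi(x)$ bounded away from $\Sigma_t$, together with at least $\beta_0n$ consecutive solutions $a$ of $H\gamma_ta=x$, all within $b$ of $1$, such that
\begin{equation}\label{WindowEq}
\psi(\Phi\gamma_tra)\le\psi(\Phi x)-\beta_0\quad\text{for all }r\in K\setminus\{1\}.
\end{equation}
Here $\psi=\theta$ if $\Phi(x)$ is in the belt, and $\psi=\langle\cdot,\jj\rangle$ otherwise. The constant $\beta_0$ does not depend on the $\gamma'_e$. We make this choice, and all similar ones, by Borel rules.

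For a small constant $d_0$, let $B^\circ$ be the set of $a\in B$ that are at distance at least $d_0$ from the exceptional fibres, and whose $q$ images have shadows at least $30/n$ apart. Along a fibre, each difference $\Phi p'-\Phi p''$ is a trigonometric polynomial of degree $1$ in the doubled parameter. Away from the exceptional fibres, its maximum norm is bounded below, and so are the angles between the fibrations. This gives two facts.
\begin{itemize}
\item[(B1)] For each $x$, the condition on shadows discards only $O(\sqrt n)$ further points over $x$.
\item[(B2)] For each $x$, and each subset of $S^2$ of diameter $O(1/n)$, only $O(1)$ points of $B^\circ$ over $x$ have another image whose shadow is in that subset.
\end{itemize}

\section{Absorbers}\label{SecAbs}

A finite set $Z\subset S^2$ is {\em $\beta$-thin} if at most $\beta n$ of its points are within $100/n$ of any one circle. Let $d_1$ be a small constant. A list of points of $X$ is {\em clear of $Z$} if their shadows are at least $30/n$ from each other and from $Z$, and at least $d_1$ from $\Sigma$.

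A {\em switch} is a pair of points of $B'$ in the same $K$-orbit, called its {\em off point} and its {\em on point}. Its {\em effect} is $T\delta_{\rm on}-T\delta_{\rm off}$.

Every point constructed below has the form $gv$, for a reference point $v$ and a specified $g\in G$. The identities come from identities in $G$. So they remain true when $v$ is moved and the elements $g$ are kept.

\begin{lem}\label{ChainLem}
Let $x=Hgv$ and $x'=Hg'v$, with $g,g'$ short. There is a random list of $O(1)$ switches with the following properties.
\begin{enumerate}
\item The total effect is $\delta_{x'}-\delta_x$. The images of the off points are $x$ and a list of {\em new points}. Every image of an on point is $x'$ or a new point.
\item If $Z$ is $\beta$-thin, the new points are clear of $Z\cup\{\Phi x,\Phi x'\}$ with probability $1-O(\beta+d_1)-o(1)$.
\item The group elements are short. They are determined by the words for $g,g'$, by one of $O(1)$ patterns, and by a sequence of letters. An outcome with $m$ letters has probability $O(n^{-m})$.
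\item Suppose each of $x,x'$ is random, and is within $o(1/n)$ of a uniform point of $X$. Then the shadow of each new point falls in a given disc of radius $1/n$ with probability $O(n^{-2})$.
\end{enumerate}
\end{lem}

\begin{proof}
We start with a {\em demand} $+1$ at $x'$ and a demand $-1$ at $x$.

{\em Step 1: moving the demands to the north cap.}
Consider a demand $\epsilon=\pm1$ at $y$. Choose $a$ at random in the window of $y$. By \eqref{DefP},
\[
T\delta_a-T\delta_{r_ta}=\delta_{Ha}-\delta_{Hr_ta}+\sum_{r\in K_t}\bigl(\delta_{H\gamma_tra}-\delta_{H\gamma_trr_ta}\bigr).
\]
One term is $\delta_y$. Take the switch $\{a,r_ta\}$, with $a$ as the on point if $\epsilon=1$ and as the off point if $\epsilon=-1$. It meets the demand at $y$. The other terms create new demands $\pm1$, whose sum is $\epsilon$.

We do this once at $x$ and at $x'$, and then at every demand whose shadow is outside the north cap. The points $Ha$ and $Hr_ta$ have shadows in the north cap. By \eqref{WindowEq}, the other demands leave the south cap after $O(1)$ generations, and then cross the belt after $O(1)$ more. At the end, we pair the demands $-1$ with the demands $+1$. For each pair $y,y'$, it remains to produce the effect $\delta_{y'}-\delta_y$.

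{\em Step 2: paths.}
For $e=0,1,2,3$, a {\em step of type $e$} is an element of $\sigma^{-e}H\sigma^e$. Types $0,2$ are left multiplications about the axes $\ii,\jj$. Types $1,3$ are right multiplications about the two diagonals between these axes. For small $b$, the four directions are uniformly transverse in $B$ to each other, and to the $p$-fibres for $p\in P\setminus\{1\}$. A step of type $e$ from $z$ does not change the point $H\sigma^ez$, which we call its {\em slot}.

Consider a path of steps in $B'$, in which consecutive types differ. At a point $z$ between types $e$ and $e'$, put the switch with off point $\sigma^ez$ and on point $\sigma^{e'}z$. Since $P\setminus\{1\}$ is invariant under right composition with $\sigma$, its effect is $\delta_{H\sigma^{e'}z}-\delta_{H\sigma^ez}$. The effects telescope. So we need a path from the slot $y$ to the slot $y'$. Its new points are the intermediate slots and the points $Hpz$, with $p\in P\setminus\{1\}$.

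Fix a small ball $U\subset B'$, with centre $o$ within $b$ of $1$, on whose closure the maps $\Phi p$, $p\in P^+$, have pairwise disjoint ranges. The points $y,y'$ have lifts within $b$ of $1$. Using $e=0$ or $1$, we may write each of them as $H\sigma^eg''v$, where $g''$ is short and preserves orientation, and $g''v$ is within $b$ of $1$.

Two perpendicular axes generate the Lie algebra of $S^3$. So any curve can be followed as closely as we like by steps alternating between two such axes, with angles in $(-\frac\pi4,\frac\pi4)\setminus\{0\}$. We may choose each angle independently and uniformly among the multiples of $2\pi/n$ in a small fixed interval, bounded away from $0$. We call such steps {\em random}. Begin at a random point of a small arc of the fibre of $y$. Go by random left steps to a point $z$ very close to $o$. Similarly, go from $y'$ by random right steps to a point $z'$ very close to $o$. Then $z'=\lambda z\rho$, with $\lambda,\rho$ short.

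{\em Step 3: joining $z$ to $z'$.}
We apply Zigzag Lemma, with $\delta$ so small that the path stays in $U$. Write $\lambda$ as a bounded word in left steps, and $\rho$ as a bounded word in right steps. The latter is possible because $e^{\pi\kk/8}$ is such a word. Take all the angles in $[2\pi,4\pi)$. Cut each of the two words into $M-3$ small {\em fixed} steps, with angles bounded below by a constant. These give $c_0$ and $c_N$, where $c_0$ rests during its first three moves and $c_N$ rests during its last three. All the other $c_i$ consist of independent random steps with alternating axes. By compactness, $N$ and $M\ge10$ are bounded, and finitely many choices of the intervals suffice.

Joining the three paths and omitting the rests, we obtain the path from $y$ to $y'$.

{\em Step 4: the properties.}
A demand $-1$ is an image of the off point of the switch that meets it. A demand $+1$, other than $x'$, is an image of the off point of the switch that created it. The same holds with the signs and the two states exchanged. Together with the telescoping, this gives the first property. The third is clear from the construction.

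For the second property, consider Steps 1 and 2. There each point is chosen among at least $cn$ consecutive points of a fibre, for a constant $c>0$. The other shadows $\Phi p$ that we use then move along circles of radius bounded below. They avoid $Z$, the earlier shadows and the neighbourhood of $\Sigma$, except with probability $O(\beta+d_1)+o(1)$. The fibre is bounded away from the exceptional ones, either because it contains a window or because its slot is already clear. So these shadows also avoid each other with probability $1-o(1)$. This includes the slots of the first and last steps of Step 3.

In Step 3, the position at any time depends on an initial segment of the random steps of one even sequence, counted from $\lambda$, and on an initial segment of one odd sequence. We call these the two {\em stacks}. The order of the moves in Zigzag Lemma shows that two different times have the same stacks only if they are separated by one fixed step. We evaluate the slot of a random step at the end where that step is not on the stack, and the slot of a fixed step at either end.

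Varying the top step of a non-empty stack moves each shadow evaluated at that time along a circle of radius bounded below. For a slot, this holds because the top step has a different type. So the shadow avoids $Z$, the earlier shadows and the neighbourhood of $\Sigma$, as before.

It remains to compare two new points of Step 3. If their stacks differ, then one of them has a top step on which the other does not depend. Varying it separates them with probability $1-O(1/n)$. If the stacks agree and the two points use different maps $\Phi p$, they are separated by the choice of $U$. Otherwise they differ by one fixed step transverse to the $p$-fibres, and their shadows are a constant distance apart.

For the last property, suppose a stack has at least three steps. Its top three angles are non-singular Euler coordinates for the position. So the position has bounded density at scale $1/n$, and so has each shadow. Every other new point comes from a lift of $x$ or $x'$ by a pattern and fresh letters alone, with no fixed step. By the bound $O(n^{-m})$, we may replace the letters by uniform independent ones at the cost of a constant factor. The first of them makes the lift uniform in $S^3$, up to $o(1/n)$, and the rest act by isometries.
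\end{proof}

The first and third properties do not use the separation property of $U$. If only these are needed, we may take $U$ to be the ball of radius $b$ about $1$. Then, for a given bound on the lengths of $g,g'$, their constants do not depend on the $\gamma'_e$.

\begin{prop}\label{AbsProp}
Let $x_i=Hg_iv$, $1\le i\le q$, with $g_i$ short. There are random lists of $O(1)$ off points and on points, with
\[
\sum_{\rm on}T\delta_a-\sum_{\rm off}T\delta_a=\delta_{x_1}+\dots+\delta_{x_q},
\]
such that every image of an on point is some $x_i$ or an image of an off point. If $d_1,\beta$ are small and $Z$ is $\beta$-thin, then with probability at least $\frac12$ the images of the off points are clear of $Z\cup\{\Phi x_1,\dots,\Phi x_q\}$. The last two properties in Lemma \ref{ChainLem} also hold.
\end{prop}

\begin{proof}
Choose $a$ at random in the window of $x_1$, and make it an on point. Its other images $y_2,\dots,y_q$ are clear with probability $1-O(\beta+d_1)-o(1)$. Apply Lemma \ref{ChainLem} to the pairs $y_i,x_i$ in turn, each time adding the earlier shadows to $Z$.
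\end{proof}

Suppose the images are clear, and let $v$ range over a convex polyhedron $Q$ of diameter at most $1/(100n)$, within $1/n$ of the reference point. The off and on points sweep out copies of $Q$, the {\em off pieces} and the {\em on pieces}. We call this an {\em absorber} with {\em cell} $Q$. Its off pieces form a packing. For any polyhedron $E\subset Q$, we may {\em turn it on} over $E$, by replacing the part $E$ of every off piece with the part $E$ of every on piece. This covers the sets $Hg_iE$, and changes nothing else in $X$.

\begin{prop}\label{FracProp}
Let $d_0$ and then $\beta$ be small. Let $Z$ be $\beta$-thin, and let $D\subset X$ be a closed set whose shadow is within $10/n$ of $Z$. Then there is a Borel function $F$ with $0\le F=O(1/n)$ and $TF=1$ on $X\setminus D$. It is supported on the points of $B^\circ$ that have no image in $D$.
\end{prop}

\begin{proof}
For $x\in X$, choose a lift $v$ uniformly, and apply Proposition \ref{AbsProp} with all $g_i=1$. Let $k_x$ be the expectation of $\frac1q(\sum_{\rm on}\delta_a-\sum_{\rm off}\delta_a)$. Then $Tk_x=\delta_x$. Given the pattern, the letters and the place of a point in the list, that point determines $v$. So the third property in Lemma \ref{ChainLem} gives
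\[
\sum_x|k_x(a)|\le C_0/n\quad\text{for every }a.
\]
Here we use the version of the lemma described after its proof. There are $q-1$ chains of switches, each with weight $1/q$, so $C_0$ does not depend on the $\gamma'_e$. For a bounded function $y$ on $X$, the function $\mathcal Ry=\sum_xy(x)k_x$ is supported in $B'$ and satisfies $T\mathcal Ry=y$ and $|\mathcal Ry|\le C_0\|y\|_\infty/n$.

By Lemma \ref{QuadLem}, we have $|\mu-TF_0/n|\le\varepsilon'+o(1)$. Hence
\[
F_1=\tfrac1\mu\bigl(\tfrac1nF_0+\mathcal R(\mu-\tfrac1nTF_0)\bigr)
\]
is non-negative, is at least $1/(2\mu n)$ on $B'$, and satisfies $TF_1=1$.

Now restrict $F_1$ to $B^\circ$. Fix a small $d>0$. By (B1) and compactness, the resulting deficit is at most $d$ outside the $d$-neighbourhood of $\Sigma$, provided $d_0$ is small enough. For $x$ with shadow in that neighbourhood, spread the deficit at $x$ evenly over the points of $B^\circ$ in its window. The fibre of a window is transverse to all the other fibrations, with a bound independent of $d,d_0$. So the other images of these points add only $O(d)$ at any point of $X$. Next, delete the points with an image in $D$. By (B2), this changes the value at $x\notin D$ by $O(\beta)$. We obtain $F_2\ge0$, with $|1-TF_2|$ as small as we like on $X\setminus D$.

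For $x\notin D$, define $k'_x$ like $k_x$, but use the small ball $U$ and condition on the images being clear. Then $k'_x$ is supported on the points of $B'\cap B^\circ$ with no image in $D$, where $F_2\ge1/(2\mu n)$. Moreover $\sum_x|k'_x|=O(1/n)$, with a constant independent of $d,d_0,\beta$. So $F=F_2+\sum_{x\notin D}(1-TF_2(x))k'_x$ has the required properties.
\end{proof}

\section{Near Tilings}\label{SecNear}

\subsection{The Network}

Let $w$ be a small constant, and put $\varrho=(w/n)^{1/3}$. Let $V$ be the cube $[-\varrho,\varrho]^3$ in the gnomonic chart at $1$. It serves as a parameter space. Cut $V$ into cubes of side $(1+o(1))/n$, called {\em blocks}. There are about $8wn^2$ of them. Triangulate $V$ regularly, with $O(1)$ tetrahedra of diameter less than $1/(200n)$ in each block. Near the centre of each block, fix a {\em target}, which is a ball of radius $c/n$ well inside one tetrahedron. Later we move the vertices of the triangulation by at most $n^{-2}$.

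By Lemma \ref{ShortLem}, there is a symmetric set $\mathcal N\subset\Gamma$ of $O(1)$ short elements, which lies in the ball of radius $\varrho/10$ about $1$, is $\varrho/100$-dense there, and contains $1$, $e^{2\pi\ii/n}$ and $e^{2\pi\jj/n}$. Let $\mathcal S$ consist of $\sigma$ and the left and right multiplications by $\mathcal N$.

A {\em copy} of a block is its image in $X$ under a short right multiplication. Each block gets the following copies.
\begin{itemize}
\item For each $s\in\mathcal S$, two groups $O_s$ and $I_s$ of $M_1$ copies each.
\item A group of $M_2$ {\em core} copies.
\item At most one {\em port}.
\end{itemize}
Here $M_1$ is large in terms of $q$, and $M_2$ is large in terms of $q$, $M_1$ and $|\mathcal S|$. We use two kinds of absorbers.
\begin{itemize}
\item {\em Edge absorbers.} Let $s\in\mathcal S$, and let $\tau,\tau'$ be tetrahedra with $s\tau$ within $1/(100n)$ of $\tau'$. Take the cell $\tau\cap s^{-1}\tau'$. There is one absorber for each set of $q$ points among the $O_s$-copies of $v$ and the $I_s$-copies of $sv$. Absorbers whose cells end up without interior are ignored.
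\item {\em Vertex absorbers.} Take any tetrahedron as the cell. There is one absorber for each set of $q$ copies of $v$, of which at most one is not a core copy.
\end{itemize}

Let $I\ge q$ bound the number of images of the off pieces of an absorber. The ports are divided into {\em families}. There is a family $0$, and a family $(p,i,e)$ for each $p\in P$, $1\le i\le I$ and $1\le e\le q+1$.

\begin{lem}\label{NetLem}
For small $w$, the copies and the absorbers can be placed with the following properties.
\begin{enumerate}
\item The copies and the images of the off pieces are pairwise disjoint. Their shadows are within $10/n$ of an $O(w)$-thin set. Distinct ports are at least $1/n$ apart.
\item There is $c(w)>0$ such that, for every $x\in X$ and every family, at least $c(w)n$ points of $B^\circ$ over $x$ have all their other images well inside targets of ports of that family.
\end{enumerate}
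\end{lem}

\begin{proof}
Take a uniform Poisson process on $X$, whose mean number of points is half the number of blocks. Assign distinct blocks to the points independently of their positions, and give each point a random family. Discard the points whose shadows are within $20/n$ of another. At each remaining point, place a port whose target is centred within $o(1/n)$ of it, by Lemma \ref{ShortLem}.

A constant proportion of the window of $x$ lies in $B^\circ$. Each of these points has the property in the second statement with probability bounded below. By (B2), each such event depends on only $O(1)$ others. So the second statement fails with exponentially small probability. A union bound over a fine net of polynomial size gives it for all $x$.

Place the other copies one at a time, by rounding uniform right multiplications. Condition on the shadow of the centre being at least $30/n$ from those already used. This has probability at least $\frac12$, because only $O(wn^2)$ shadows are ever used. Then place the absorbers one at a time by Proposition \ref{AbsProp}, conditioning on being clear of the shadows already used. We stop if these cease to be $Cw$-thin, where $C$ is a large constant independent of $w$.

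Fix a circle. Divide the $O(wn^2)$ absorbers into $O(1)$ classes, so that no two in a class involve the same copy. Each conditioning at most doubles probabilities. So by the last property in Lemma \ref{ChainLem}, any $\ell$ absorbers of a class all put a shadow within $200/n$ of the circle with probability at most $(O(1)/n)^\ell$. Thus some $\ell$ of them do so with probability at most $(O(wn)/\ell)^\ell$. This is exponentially small when $\ell$ is a large multiple of $wn$. The same holds for the copies. A union bound over polynomially many circles shows that, with probability tending to $1$, we never stop.
\end{proof}

\subsection{Covering the Rest}

\begin{prop}\label{NearProp}
There is a packing $A_0$, consisting of the off pieces and finitely many convex polyhedra of diameter less than $1/(100n)$, which leaves exactly the following set uncovered. It is the union of the copies, with finitely many polyhedra removed. These polyhedra have connected complements, and lie in disjoint closed balls inside the targets of family $0$.
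\end{prop}

\begin{proof}
Let $\eta$ be small. Call $Y\subset X$ {\em sparse} if, for every $x$, only $O(\eta)n$ points of $B^\circ$ over $x$ have another image in $Y$. Constants in $O(\eta)$ do not depend on $\eta$. In the union bounds below, $x$ runs over a fine net of polynomial size, and the sets are enlarged slightly to allow for this.

{\em Step 1: walls.}
Triangulate $X$ by well shaped tetrahedra of size comparable to $1/n$ and diameter at most $1/n$, called {\em patches}. Move the vertices of this triangulation, and those of $V$, independently and uniformly within distance $n^{-2}$. The {\em walls} are the faces of the patches, of the copies, and of the images of the off pieces. A given point is within $10n^{-3}$ of a wall with probability $O(1/n)$. By (B2), each vertex affects $O(1)$ points over $x$, and only $O(n)$ vertices matter. By McDiarmid's inequality, we may assume that the $9n^{-3}$-neighbourhood of the walls is sparse.

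Let $D$ be the union of the copies and the images of the off pieces. Take $F$ from Proposition \ref{FracProp}, and set it to $0$ at points with an image within $n^{-3}$ of a wall. Then $TF\le1$. Moreover, $TF=1-O(\eta)$ outside $D$ and the $n^{-3}$-neighbourhood of the walls.

{\em Step 2: a finite hypergraph.}
In the gnomonic chart at the centre of each patch, choose independently a uniformly random cubic grid of mesh $s=n^{-3}/10$. An orthonormal frame in the patch is {\em centred} in a grid cube if its base point is within $\eta s$ of the centre, and its axes are within $\eta$ of those of the grid. Every frame is centred with the same probability $\zeta>0$, up to a relative error $o(1)$.

Give the space of frames of $B$ the product of volume and the uniform probability measure. For a set $E$ of $q$ grid cubes, let $\nu(E)$ be $s^{-3}\zeta^{-q}$ times the integral of $F$ over the frames whose $q$ images are centred in the cubes of $E$, one in each. If $\nu(E)>0$, then these cubes lie inside their patches and miss $D$.

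Fix the grid in one patch, and a cube $Q$ of it. The frames centred in $Q$ have measure $(1+o(1))\zeta s^3$. The images of a point of $B^\circ$ lie in distinct patches. So the expectation of $\sum_{E\ni Q}\nu(E)$ is an average of $TF$ over part of $Q$, up to $o(1)$. By (B2), each other patch changes this sum by $O(1/n)$, and only $O(n)$ patches matter. By McDiarmid's inequality, we may assume that the sum is at most $1+\eta$ for every $Q$. We may also assume that it is $1-O(\eta)$ when $Q$ is {\em full}, meaning that $Q$ lies in its patch and misses $D$ and the $n^{-3}$-neighbourhood of the walls. Again by (B2), the sets $E$ containing two given cubes have total weight $O(1/n)$.

Take each $E$ as an edge with probability $\sqrt n\,\nu(E)$. By Chernoff's bound, we get a hypergraph with degrees at most $\Delta=(1+2\eta)\sqrt n$ and codegrees at most $\Delta^{1/2}$. The full cubes have degree $(1-O(\eta))\Delta$.

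{\em Step 3: the matching.}
For $x$ in the net, list the full cubes that contain another image of a point of $B^\circ$ over $x$. Each occurs $O(1)$ times. Let $\omega_x(E)$ count the entries of the list that belong to $E$. Apply the theorem of Ehard, Glock and Joos to those $\omega_x$ whose lists have at least $\eta n$ entries. We obtain a matching that leaves only $O(\eta)n$ entries of any list unmatched.

For each edge of the matching, choose a frame that contributes to its weight. Take the cube of side $(1-20\eta)s$ about this frame. Its images lie in the interiors of the $q$ grid cubes, and cover them up to margins of width $O(\eta s)$. Add these cubes to the off pieces.

Let $Y$ be the closure of the uncovered part of $X\setminus D$. A point near $Y$ is near a wall, or in a margin, or in an unmatched full cube. The margins of all the grid cubes form a sparse set, by one more use of McDiarmid's inequality in Step 2. So a neighbourhood of $Y$ is sparse.

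{\em Step 4: covering $Y$.}
Cut $X$ into well shaped convex cells of a size $s'$ that is much smaller than all the lengths used so far. For each cell meeting $Y$, choose a point $x$ of it. The $c(w)n$ points over $x$ given by Lemma \ref{NetLem} for family $0$ are the {\em candidates} of the cell. Two candidates of different cells conflict if one of the other images of the first is within $10s'$ of one of the other images of the second. Since a neighbourhood of $Y$ is sparse, each candidate has $O(\eta)n$ conflicts. (The sparseness estimates hold equally for a slight enlargement of $B^\circ$, which allows for the displacement $10s'$.)

For small $\eta$, Haxell's theorem selects candidates without conflicts. At each selected candidate, add the corresponding copy of the part of $Y$ in the cell, and cut it into convex polyhedra. This covers $Y$ exactly, and the other images lie in disjoint balls inside the targets. The complement of $Y$ consists of polyhedra with connected interiors, each much larger in diameter than $s'$. So no cell encloses a cavity of $Y$, and these images have connected complements.
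\end{proof}

\section{Geometric Realisation}\label{SecGeom}

\subsection{Divisibility}

Suppose a packing covers everything outside the copies. For $v\in V$, let $m(v)$ be the number of copies of $v$ that it leaves uncovered.

\begin{lem}\label{DivLem}
There are polyhedral functions $\varphi_s$, supported in $V\cap s^{-1}V$, such that
\[
m(v)\equiv\sum_{s\in\mathcal S}\bigl(\varphi_s(v)-\varphi_s(s^{-1}v)\bigr)\pmod q.
\]
\end{lem}

\begin{proof}
We first claim that if $g\in G$ and $v,gv\in V$, then $g$ is a word in $\mathcal S\cup\mathcal S^{-1}$ that takes $v$ to $gv$ through the interior of $V$. Left multiplications by $\mathcal N$ bring $v$ and $gv$ within $\varrho/20$ of $1$. Using $\sigma$ if necessary, we may then assume that $gx=\lambda x\rho$, with $\lambda\rho$ within $\varrho/10$ of $1$. Write $\lambda,\rho$ as words in $e^{\pm2\pi\ii/n}$ and $e^{\pm2\pi\jj/n}$, with trivial steps inserted. Steps from $\mathcal N$ can follow any slow curve within $\varrho/100$. So Zigzag Lemma applies with $o=1$ and $\delta=\varrho/5$, and the claim follows. The word may be very long, which does no harm.

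Now work modulo the functions $1_{gE}-1_E$, where $g\in G$ and $E$ is a polyhedron. Let $A'$ be the packing, and let $\Omega$ be a polyhedral fundamental domain of $H$. Each image of $A'$ is equivalent to $A'$, and each copy is equivalent to its block. So $m$ is equivalent to $1_\Omega-q1_{A'}$.

The group generated by $H$ and the right multiplication by $e^{\pi\ii/q}$ lies in $G$, and contains $H$ with index $q$. So $1_\Omega$ is equivalent to $q$ times a polyhedral function. Therefore $m$ is congruent modulo $q$ to a finite sum of functions $1_{gE}-1_E$.

Choose a map $S^3\to V$ that is the identity on $V$, and is given by elements of $G$ on finitely many polyhedra. Pushing the congruence forward and subdividing, we may assume that $E,gE\subset V$ in every term. By the claim and compactness, we may subdivide further, so that one word for $g$ keeps all of $E$ in $V$. Then $1_{gE}-1_E$ telescopes into the required form.
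\end{proof}

\subsection{Connecting the Tile}

A {\em bundle} is an absorber, or one of the convex polyhedra in Proposition \ref{NearProp}. In either case, it has a convex cell, some pieces congruent to the cell, and at most $I$ numbered images in $X$. For an absorber, these are the images of the off pieces. To {\em drill} a subset of the cell is to remove it from all the pieces, whether off or on. This uncovers the same subset in each image.

For every image of every bundle, and every family $(p,i,e)$, choose a {\em berth}. This is a congruent copy of the cell near $B$, one of whose images is the given one, and whose other images lie in distinct ports of that family. Berths exist by Lemma \ref{NetLem}. They may overlap, because we shall use only thin parts of them.

Choose a simple closed polygon $C$ within $101b$ of $1$ that passes through the interior of every piece of every bundle, and of every berth. Take $C$ in general position with respect to the finitely many elements of $G$ involved. Then its images cross all faces transversally. Moreover, $gc=g'c'$ with $c,c'\in C$ forces $c=c'$, and forces $g^{-1}g'$ to be the identity or a reflection. By Lemma \ref{GenLem}, the images of $C$ in $X$ are disjoint simple curves. So a thin polyhedral tube $\widehat C$ about $C$ is a packing. We add $\widehat C$ to the tile and make three repairs.

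{\em Drilling.}
Whenever an image of $C$ passes through an image of a bundle, it marks an arc in the cell. Drill the corresponding part of $\widehat C$. In at least one image of the bundle, this part is filled by $\widehat C$ itself. In each remaining image it leaves a {\em hole}. Label the hole by $(p,i)$, where $Hp$ is a map by which $C$ marks the arc, and $i$ is the number of the image containing the hole.

{\em Filling the holes.}
The arc has diameter at most $1/(100n)$. So along it, the $q$ images of $C$ meet at most $q$ ports. Choose $e\le q+1$ so that none of them is in the family $(p,i,e)$. Fill the hole by adding the corresponding part of the berth for that family. The other images of the filling lie in distinct ports of the family.

{\em Linking.}
In the cell of each bundle, for every pair $(p,e)$, choose a polygonal tree in general position with an end on every marked arc. Drill a much thinner tube about it, outside the parts already drilled. Fill its $i$-th image from the berth for the family $(p,i,e)$. We call this filling a {\em link}.

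\begin{lem}\label{TubeLem}
If the tubes are thin enough, the result is a packing $A_1$ that covers everything outside the copies. It has the following properties.
\begin{enumerate}
\item The tube $\widehat C$, the fillings, the links and the drilled convex polyhedra together form a polyhedron with connected interior.
\item Each drilled piece of each absorber, whether off or on, touches $\widehat C$.
\item Say that a copy of $v$ has a {\em defect} if it is covered by one of the new tubes, and that an absorber has a defect at $v$ if it is drilled there. At most $2q+2$ defects concern any point $v$, or any pair $v,sv$. They occur only in thin tubes about a finite $1$-complex.
\end{enumerate}
\end{lem}

\begin{proof}
Every drilled part is refilled exactly once. So overlaps could arise only in the ports outside family $0$, between the images of $\widehat C$, of the fillings and of the links. By general position, the core curves of two such tubes can meet only at images of the same point of $C$, or of the same point of a tree.

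Holes that come from the same point in the interior of their arcs have different labels. So they use different families, and by the choice of $e$ they avoid the ports met by $C$ there. The links that come from one tree also use different families. There remain the ends of the arcs and of the trees, which we take off all the mirrors. If two core curves meet there, they are mapped by the same group element. Then the tubes are adjacent and do not overlap, as they are at their common source. So $A_1$ is a packing.

Removing thin tubes in general position does not disconnect the interior of a $3$-dimensional polyhedron. Where $C$ passes through a piece of a bundle, it marks an arc of that bundle, and the drilled part of that piece is occupied by $\widehat C$. So the piece touches $\widehat C$. In the same way, $C$ marks an arc where it passes through a berth. The link in that berth ends on this arc, and on all the holes filled from that berth. So it joins those fillings to $\widehat C$. This proves the first two properties.

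By general position, the defects that concern $v$ come from at most one point of $C$ and one point of a tree. Each of the $q$ images of the point of $C$ causes at most one defect, apart from those of ports. The point of the tree causes at most one, and $v$ has at most one port. The same count applies to a pair $v,sv$, for which the ports play no role. This proves the last property.
\end{proof}

\subsection{Completing the Tiling}

\begin{prop}\label{FinalProp}
The absorbers of $A_1$ can be turned on over polyhedral sets, so that the resulting polyhedron $A$ satisfies \eqref{TileEq} and has connected interior.
\end{prop}

\begin{proof}
Apply Lemma \ref{DivLem} to $A_1$. An absorber is {\em usable} at $v$ if it is not drilled there, and its $q$ points are still uncovered.

First consider the edge absorbers for a fixed $s$. At $v\in V\cap s^{-1}V$, list all the sets of usable edge absorbers that have disjoint sets of points, and take a number of $O_s$-copies congruent to $\varphi_s(v)$ modulo $q$. The number of $I_s$-copies of $sv$ taken is then congruent to $-\varphi_s(v)$. Elsewhere in $V\cup s^{-1}V$, the list consists of the empty set.

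A single absorber can supply any residue, there are at most $2q+2$ defects, and $M_1$ is large. So the list is not empty. Moreover, any usable absorber is on in some entry, any absorber is off in some entry, and any given copy is left untaken in some entry. Triangulate so that the lists are constant on the tetrahedra, and so that all the cells and tubes are subcomplexes. Choose the entries by Lemma \ref{WadaLem}.

After doing this for all $s$, the number of uncovered copies of each $v$ is divisible by $q$. Now list all the partitions of these copies into the sets of points of usable vertex absorbers. To obtain one, give each uncovered copy outside the core its own $q-1$ core copies, and divide the remaining core copies into sets of size $q$. Since $M_2$ is large, this can be done avoiding the defects. It can also be done using any one usable absorber, or avoiding any one absorber. Refine the triangulation, and choose the entries by Lemma \ref{WadaLem} again. Now every point of $X$ is covered once, which is \eqref{TileEq}.

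It remains to attach the pieces of the absorbers. Fix an absorber and one of its two states. Let $E$ be the part of its drilled cell on which some entry of the list has this state. We check that $E$ has connected interior, and touches the tube about every marked arc.

For the off state, for an edge absorber, and for a vertex absorber with only core copies, $E$ is the convex cell with thin tubes removed. For the on state of a vertex absorber with a port, the polyhedra in Proposition \ref{NearProp} may also be removed. They lie in disjoint balls inside the cell and have connected complements, and every marked arc reaches the boundary of the cell. For the on state of a vertex absorber with a copy from $O_s$ or $I_s$, the set $E$ is the part where that copy was left untaken, with thin tubes removed. Here the assertion follows from the first use of Lemma \ref{WadaLem}.

By Lemma \ref{WadaLem}, the part of the cell where the state is actually chosen also has connected interior, and touches all these tubes. By Lemma \ref{TubeLem}, its copy in each piece therefore touches $\widehat C$. Hence $A$ has connected interior.
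\end{proof}

The polyhedron $A$ lies within $102b$ of $1$, so its diameter is less than $\varepsilon$. We have proved the main theorem, in the following more precise form.

\begin{theorem}
For every $\varepsilon>0$, there are integers $q$ and $n_0$ with the following property. For every sufficiently large multiple $n$ of $n_0$, the sphere $S^3$ has a tiling by $qn$ congruent polyhedra with connected interiors and diameter less than $\varepsilon$. The tiling is invariant under a cyclic group of order $n$ acting freely on $S^3$, and the tiles form $q$ orbits.
\end{theorem}

\end{document}
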